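# Small faces of high-dimensional polytopes

Claude

*Autonomous unpublished manuscript*

> *Abstract.* We prove that every convex polytope of sufficiently high dimension has a face of large dimension $j$ with at most $(1+\varepsilon)2^j j!$ flags. We deduce that it has either a $k$-cube as a face, or a face of some dimension $j\ge k$ with fewer than $2^j$ vertices. The cube shows that these bounds are sharp. The proof averages over faces, with weights given by minimal extension sheaves on normal cones.

A convex polytope of high dimension cannot have only complicated faces. Kalai [Kal] proved that every 5-polytope has a triangle or a quadrilateral as a face. He conjectured that, for each $k$, every polytope of sufficiently high dimension has a $k$-face which is a simplex or a combinatorial cube. This predicts that one can always find faces of large dimension which are no bigger than a cube. For simple polytopes the prediction follows from Nikulin's averaging argument [Ni], which Khovanskii extended to polytopes that are simple in edges [Kh]. The conjecture itself was recently proved for simple polytopes [DFGLZ]. For general polytopes, the published results that we know of concern faces of dimension two and three [Kal, MKK, DFGLZ].

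In this paper we prove the prediction for all polytopes. We show that every polytope of sufficiently high dimension has a face of some dimension $j\ge k$ with at most $1+\varepsilon$ times as many flags as the $j$-cube (Theorem 2.1). For vertices the bound is exact: the polytope has a $k$-cube, a $k$-simplex, or a face of large dimension $j$ with strictly fewer than $2^j$ vertices (Theorem 2.2). We bound $j$ from below but do not prescribe it. Thus we do not prove the cube–simplex conjecture, nor the existence of a face of dimension exactly $k$ with at most $2^k$ vertices.

Nikulin's argument uses the fact that a $j$-face of a simple $m$-polytope lies in exactly $m-j$ faces of dimension $j+1$. In Section 1 we attach to each face of an arbitrary polytope a polynomial, which records the intersection cohomology of its normal cone and whose exponents take the place of $m-j$. The averaging argument survives provided that these exponents are large. Intersection cohomology was first used in this circle of ideas by Kalai [Kal]; see also Timorin's treatment of Khovanskii's theorem [Ti].

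The exponents of a given polytope may be small, so we must pass to a suitable face. In Section 2 we find faces with linearly many facets, and in Section 3 we deduce that the mean exponent cannot stay bounded. In Section 4 we show that it would stay bounded if all large faces had too many flags.

## 1 Minimal extension sheaves and weights on faces

In this section we recall the facts about intersection cohomology of fans that we need, and translate them into inequalities for a system of weights on the faces of a polytope.

### 1.1 Sheaves on the faces of a cone

Let $\sigma\subset\mathbb R^r$ be a pointed polyhedral cone of dimension $r$. Its toric $g$-polynomial $g(\sigma,t)=\sum g_i(\sigma)t^i$ is defined in [St] by $g(0,t)=1$, by $\deg g(\sigma,t)<r/2$ for $r>0$, and by

$$t^r g(\sigma,t^{-1})=\sum_{\tau\le\sigma} g(\tau,t)(t-1)^{r-\dim\tau}.\tag{1.1}$$

We have $g_0(\sigma)=1$, and a pyramid has the same $g$-polynomial as its base.

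Let $A$ be the ring of polynomial functions on $\mathbb R^r$, with linear forms in degree one, and let $A_\tau$ be the ring of polynomial functions on the span of a face $\tau$. Let $\mathcal L$ be the **minimal extension sheaf** on the fan of faces of $\sigma$. It is a flabby sheaf of graded $A$-modules for the topology whose open sets are subfans. We write $\mathcal L(\tau,\partial\tau)$ for the kernel of $\mathcal L(\tau)\to\mathcal L(\partial\tau)$. The following is proved in [BBFK, BL], given Karu's hard Lefschetz theorem [Kar]; see [Br] for a survey.

**Theorem 1.1.**

(a) *The $A_\tau$-module $\mathcal L(\tau)$ is free, with $g_i(\tau)$ generators in degree $i$. The $A_\tau$-module $\mathcal L(\tau,\partial\tau)$ is free, with $g_i(\tau)$ generators in degree $\dim\tau-i$.*

(b) *Let $r>0$, let $v$ be an interior point of $\sigma$, let $A'\subset A$ be the ring of polynomial functions on $\mathbb R^r/\mathbb Rv$, and let $\ell$ be a linear form with $\ell(v)>0$. Then $\mathcal L(\partial\sigma)$ is a free $A'$-module with a basis of the form $\{\ell^a u\mid 0\le a<r-2\deg u\}$, where $u$ runs over a set of homogeneous elements, $g_i(\sigma)$ of which have degree $i$.*

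(c) *For any subdivision $\Sigma$ of $\sigma$, the module $\mathcal L(\sigma)$ is a direct summand of the global sections of the minimal extension sheaf of $\Sigma$.*

**Lemma 1.2.** *Suppose that $r>0$.*

(a) *For any ray $\rho$ of $\sigma$ we have $g(\sigma,1)\le\sum g(\tau,1)$, where the sum is over facets $\tau$ not containing $\rho$.*

(b) *For any $k$ we have $\sum_{i\le k}(r-2i)g_i(\sigma)\le\sum_\tau\sum_{i\le k}g_i(\tau)$, where $\tau$ runs over all facets.*

(c) *Let $N_b$ be the number of $b$-dimensional faces of $\sigma$. If $r/2\le b\le r$, then $N_b\le(r-b+1)N_{b-1}$.*

**Proof:** The cones $\rho+\tau$, for $\tau$ as in (a), are the maximal cones of a subdivision of $\sigma$. So $\mathcal L(\sigma)$ embeds in the sum of the stalks at these cones, which is a free $A$-module of rank $\sum g(\tau,1)$. This proves (a).

The basis elements $\ell^a u$ with $\deg u\le k$ span a free $A'$-module whose rank is the left side of (b). This module embeds in $\bigoplus_\tau\mathcal L(\tau)$, and its image in $\mathcal L(\tau)$ lies in the submodule generated in degrees at most $k$. Since $A'\to A_\tau$ is an isomorphism for every facet $\tau$, comparing ranks gives (b).

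For (c), let $\Sigma_b$ be the fan of faces of dimension at most $b$, and consider the exact sequence

$$0\to\bigoplus_{\dim\tau=b}\mathcal L(\tau,\partial\tau)\to\mathcal L(\Sigma_b)\to\mathcal L(\Sigma_{b-1})\to0.$$

The left term has $N_b$ minimal generators in degree $b$. The middle term has none, because it is a quotient of $\mathcal L(\sigma)$. Therefore $N_b\le\dim\operatorname{Tor}_1^A(\mathcal L(\Sigma_{b-1}),\mathbb R)_b$.

Now $\mathcal L(\Sigma_{b-1})$ is filtered by the modules $\mathcal L(\tau,\partial\tau)$ with $\dim\tau\le b-1$, and $\operatorname{Tor}_1^A(A_\tau,\mathbb R)=\tau^\perp$ lies in degree one. So only generators of degree $b-1$ contribute. There is one of these for each face of dimension $b-1$, and it contributes at most $r-b+1$. ∎

### 1.2 Weights

Let $R$ be a polytope of dimension $m$. For a face $G$ of $R$, possibly empty, put $r=m-\dim G$. Let $\sigma(G,R)$ be the cone of affine functions which are nonnegative on $R$ and vanish on $G$. It has dimension $r$, and its faces are the cones $\sigma(F,R)$ with $G\subset F\subset R$. Its rays correspond to the facets of $R$ containing $G$, and we denote their number by $n(G)$. Its facets correspond to the faces $F$ that have $G$ as a facet, in which case we write $F\gtrdot G$.

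We define the **weight** of $G$ in $R$ to be

$$\mu_G^R(q)=\sum_i g_i(\sigma(G,R))\,q^{r-2i}.$$

This polynomial has nonnegative coefficients, and it has no constant term unless $G=R$. Putting $t=q^2$ in (1.1) gives

$$\mu_G^R(q)=\sum_{G\subset F\subset R}(q-q^{-1})^{\dim F-\dim G}\,\mu_F^R(q^{-1}).\tag{1.2}$$

We omit $R$ from the notation when it is clear from context, and we put

$$\varphi_F=\mu_F(1),\qquad M_j(q)=\sum_{\dim F=j}\mu_F(q),\qquad \Phi=M_0(1),\qquad E=M_0'(1).$$

We call $E/\Phi$ the **mean exponent** of $R$.

**Lemma 1.3.** *Let $G$ be a nonempty proper face of $R$, and let $0<p\le1$.*

(a) *$\sum_{F\gtrdot G}\mu_F(p)\le\mu_G'(p)$, with equality if $p=1$.*

(b) *$\varphi_G\le\sum_{F\gtrdot G}\bigl(1-n(F)/n(G)\bigr)\varphi_F$.*

(c) *$\sum_{j\ge0}M_j(p)(p^{-1}-p)^j\ge\Phi$.*

(d) *$M_j(1)\le\binom mj\Phi$.*

**Proof:** Differentiating (1.2) at $q=1$ gives the equality in (a). Both sides of (a) are combinations of the numbers $p^{r-1-2i}$, which are nondecreasing in $i$. Their coefficients have the same total, so the inequality follows from Lemma 1.2(b) by partial summation. Statement (b) is the average of Lemma 1.2(a) over all rays.

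By (1.2) with $G=\varnothing$, the left side of (c) equals $(\mu_\varnothing(p^{-1})-\mu_\varnothing(p))/(p^{-1}-p)$. This is a nonnegative combination of sums $p^{\delta-1}+p^{\delta-3}+\dots+p^{1-\delta}$, so it is smallest at $p=1$. Finally, (a) gives $(j+1)M_{j+1}(1)\le M_j'(1)\le(m-j)M_j(1)$, which implies (d). ∎

A **flag** of a $j$-polytope $F$ is a maximal chain of faces. We write $\operatorname{fl}(F)$ for the number of flags; it is at least $(j+1)!$, and it equals $2^jj!$ for a cube. Put

$$W(p,y)=\sum_{F\ne\varnothing}\frac{\operatorname{fl}(F)}{(\dim F)!}\,\mu_F(p)\,y^{\dim F}.$$

**Lemma 1.4.** *If $p>0$, $t\ge0$ and $p+t\le1$, then $W(p+t,u)-W(p,t+u)$ is a polynomial in $u$ with nonnegative coefficients.*

**Proof:** Since $\operatorname{fl}(F)$ is the sum of $\operatorname{fl}(G)$ over the facets $G$ of $F$, we have

$$(\partial_p-\partial_y)W=\sum_{G\neq\varnothing}\frac{\operatorname{fl}(G)}{(\dim G)!}\,y^{\dim G}\Bigl(\mu_G'(p)-\sum_{F\gtrdot G}\mu_F(p)\Bigr).$$

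For $0<p\le1$ this has nonnegative coefficients as a polynomial in $y$, by Lemma 1.3(a). Now integrate the derivative of $W(p+s,t-s+u)$ over $0\le s\le t$. ∎

**Example 1.5.** If $R$ is simple, then $\mu_F(q)=q^{m-\dim F}$ for nonempty $F$, and the mean exponent is $m$. Lemma 1.3(c) then expresses the positivity and symmetry of the $h$-vector, on which Nikulin's argument is based.

### 1.3 Kalai's identity

We will need to compare the weights in a polytope with the weights in its faces. Define an operator $D_r$ on Laurent polynomials by

$$D_r=\tfrac r2(q+q^{-1})-\tfrac12(q-q^{-1})\,q\tfrac{d}{dq},\qquad\text{so that}\qquad D_rq^\delta=\tfrac{r+\delta}2q^{\delta-1}+\tfrac{r-\delta}2q^{\delta+1}.$$

The following is a form of an identity due to Kalai and Stenson [Br, Ste]. We include a short proof.

**Proposition 1.6.** *For every polytope $Q$ there are numbers $c_R\ge0$, indexed by the nonempty proper faces $R$ of $Q$, such that for every nonempty face $F$,*

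$$D_{\dim Q-\dim F}\,\mu_F^Q=\sum_{F\subset R\subsetneq Q}c_R\,\mu_F^R.$$

**Proof:** Let $\boldsymbol\mu(q)$ be the unitriangular matrix $(\mu_G^R(q))$, indexed by nonempty faces of $Q$. Equation (1.2) says that $\boldsymbol\mu(q)=Z\boldsymbol\mu(q^{-1})$, where $Z$ has entry $(q-q^{-1})^{\dim F-\dim G}$ at $G\subset F$.

Let $D$ act on the $(G,R)$ entry of a matrix by $D_{\dim R-\dim G}$. Then $D$ is a derivation, it kills $Z$, and it commutes with the substitution $q\mapsto q^{-1}$. Hence $\boldsymbol\mu^{-1}D\boldsymbol\mu$ is invariant under this substitution. Its entries are polynomials, so it is constant. Since $\boldsymbol\mu(0)$ is the identity, this constant is $(D\boldsymbol\mu)(0)$, which is nonnegative and vanishes on the diagonal. Let $c_R$ be its $(R,Q)$ entry. ∎

Let $m=\dim Q$. Summing the identity over the vertices of $Q$, we obtain

$$\sum_Rc_R\,\Phi(R)=m\Phi(Q),\qquad\sum_Rc_R\,E(R)=(m-1)E(Q),\tag{1.3}$$

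$$\sum_Rc_R\,M_0^R(p)\ge\tfrac m2(p+p^{-1})\,M_0^Q(p)\qquad\text{for }0<p\le1.\tag{1.4}$$

## 2 Hereditary classes of polytopes

Here we state our main theorems and take the first step toward their proof, which is to find faces with linearly many facets.

### 2.1 Small faces

**Theorem 2.1.** *For every $k\ge1$ and $\varepsilon>0$ there exists $d$ such that every polytope of dimension at least $d$ has a face of some dimension $j\ge k$ with at most $(1+\varepsilon)2^jj!$ flags.*

**Theorem 2.2.** *For all $k\ge2$ and $J$ there exists $d$ such that every polytope of dimension at least $d$ has one of the following faces: a $k$-simplex, a combinatorial $k$-cube, or a face of some dimension $j\ge J$ with fewer than $2^j$ vertices.*

Taking $J=k$, and noting that a $k$-simplex has fewer than $2^k$ vertices, we get the following.

**Corollary 2.3.** *Let $k\ge 2$. Every polytope of sufficiently high dimension has a $k$-cube as a face, or a face of some dimension $j\ge k$ with fewer than $2^j$ vertices.*

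By a **hereditary class** we mean a collection $\mathcal P$ of polytopes of unbounded dimension which contains all nonempty faces of its members.

### 2.2 Pulled flags

Let $Q$ be an $m$-polytope with $n$ facets. Order the facets, and for a face $G\ne Q$ let $H(G)$ be the first facet containing $G$. We call a flag $\varnothing=F_{-1}\subset F_0\subset\dots\subset F_m=Q$ **pulled** if $F_{i+1}\not\subset H(F_i)$ for all $i<m$. Its **basis** is the set of the $m+1$ distinct facets $H(F_i)$. Taking bases gives a bijection from pulled flags to the maximal cones of the pulling triangulation of $\sigma(\varnothing,Q)$, which is a regular triangulation [DRS].

**Lemma 2.4.** *The number of pulled flags is at least $\operatorname{fl}(Q)/(m+1)!$. Each basis can be split into a first and a second part, in such a way that either part determines the basis. Consequently*

$$\operatorname{fl}(Q)\le2\,(m+1)!\,\Bigl(\frac{2en}{m+1}\Bigr)^{(m+1)/2}.\tag{2.1}$$

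**Proof:** For each maximal chain of faces $\tau_i$ of $\sigma(\varnothing,Q)$, there is a chain of cones $s_i\subset\tau_i$ of the triangulation with $\dim s_i=\dim\tau_i$. The second chain determines the first, which proves the first statement.

The second statement is the argument used for the upper bound theorem in [Mc, Se]. The triangulation is the normal fan of a simple polyhedron. A generic linear function divides the edges at each vertex, and hence the facets through it, into two classes. The vertex is the lowest point of the face spanned by its ascending edges, and the highest point of the face spanned by its descending edges.

One of the two parts has at most $(m+1)/2$ elements, and (2.1) follows. ∎

### 2.3 Faces with few facets

Fix a hereditary class $\mathcal P$. For $j\ge1$, let $x_j$ be the logarithm of the least number of facets of a $j$-dimensional member of $\mathcal P$, and put $L(j)=x_1+\dots+x_j$. The sequence $x_j$ is increasing, and every $j$-dimensional member has at least $e^{L(j)}$ flags. We will improve a bound on $x_j$ in three stages.

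**Lemma 2.5.** *We have $x_j=O(j\log^3j)$.*

**Proof:** Let $r=k(k+1)/2$, and take a member of $\mathcal P$ of dimension $r-1$. For a sequence $0=p_0\le p_1\le\dots\le p_{k+1}=r$, let $f(p)$ be the number of weakly increasing chains of faces of dimensions $p_i-1$. Suppose that $2p_i\le p_{i-1}+p_{i+1}$ and $p_i<p_{i+1}$, and let $p'$ be obtained by increasing $p_i$ by one. Applying Lemma 1.2(c) to the interval between the two neighboring faces of the chain, we get $f(p)\le rf(p')$.

Let $s_i=k+(k-1)+\dots+(k-i+1)$, so that $s_k=s_{k+1}=r$, and $2s_i-s_{i-1}-s_{i+1}=1$ for $1\le i\le k$. If $p\le s$ and $p\ne s$, then the move above is allowed at the first index where $s_i-p_i$ is maximal. So for $0\le a\le k$, the sequence $p=(0,a,s_1,\dots,s_k)$ can be turned into $s$ by $r-a$ moves, and $f(p)\le r^rf(s)$. Summing over $a$, we find a $(k-1)$-face $F$ with at most $N=(k+1)r^r$ faces. Note that $\log N=O(k^2\log k)$.

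Let $k$ be large, put $l=\lfloor k/\log^2k\rfloor$, and let $n$ be the number of facets of $F$. If $F$ has a face of codimension at most $l$ with at most $n^{2/3}$ facets, replace $F$ by that face and repeat. This stops after $O(\log k)$ steps, so we still have $\dim F\ge k/2$.

There are now at least $n^{2l/3}$ saturated chains from $F$ down to a face of codimension $l$. By (2.1), applied to a quotient of $F$, at most $2\,l!\,n^{l/2}$ of them end at any one face. Thus $n^{l/6}\le2\,l!\,N$, and so $x_{\lfloor k/2\rfloor}\le\log n=O(k\log^3k)$. ∎

The next two proofs use the following observation. Let $\alpha\geq 1$, and let $Y(j)$ be a positive sequence with $\liminf Y(j)/j^\alpha=0$. Then $Y(m)/m^\alpha$ sets a new minimum for infinitely many $m$, and for these $m$ we have

$$Y(j)\ge(j/m)^\alpha\,Y(m)\ \text{ for }j\le m,\qquad Y(m)-Y(m-1)\le\alpha Y(m)/m.\tag{2.2}$$

**Lemma 2.6.** *We have $x_m=O(\log m)$ along an infinite sequence of $m$.*

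**Proof:** By Lemma 2.5 we may apply (2.2) to $L$, with $\alpha=2.001$. For the resulting values of $m$, let $Q\in\mathcal P$ be an $m$-polytope with $n=e^{x_m}$ facets. Then

$$\operatorname{fl}(Q)\ge e^{L(m)}\ge n^{m/2.001},\tag{2.3}$$

and for large $m$ every face of dimension $b=\lfloor m/2\rfloor$ has at least $e^{L(m)/5}\ge n^{m/11}$ flags. Suppose that the lemma fails, so that $m=n^{o(1)}$.

Call a face *heavy* if it lies in at least $n^{1/30}$ facets, and put $l=\lfloor m/30\rfloor$. We first count the flags whose $l$-face is not heavy. There are at most $\operatorname{fl}(Q)\,n^{-m/11}$ faces of dimension $b$. By Lemma 1.2(c), there are at most $m!$ times as many of dimension $l$. An $l$-face which is not heavy lies in at most $n^l\cdot n^{m/30}$ flags of $Q$. So the number of these flags is at most

$$m!\,n^{m/15-m/11}\operatorname{fl}(Q)<\frac{\operatorname{fl}(Q)}{2(m+1)!}.$$

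By Lemma 2.4 and (2.3), for any order on the facets there are at least $n^{m(1/2.001-o(1))}$ pulled flags whose $l$-face is heavy.

We now choose the order, using an $\varepsilon$-net in the sense of [HW]. There are at most $n^{m+1}$ heavy faces, so a random choice gives a set $X$ of at most $\nu=\lceil n^{29/30}(m+2)\log n\rceil$ facets such that each heavy face lies in a member of $X$. Put the members of $X$ first. If the $l$-face of a pulled flag is heavy, then so are all of its smaller faces, and the basis has at least $m/30$ elements in $X$.

Define the *cost* of a set of facets with $a$ elements in $X$ and $a'$ elements outside $X$ to be $\nu^an^{a'}$. The bases that we are counting have cost at most

$$n^{m+1}(\nu/n)^{m/30}=n^{m(1-1/900+o(1))},$$

so one of the two parts of each has cost at most $\kappa=n^{m(1/2-1/1800+o(1))}$. There are at most $(m+2)^2\kappa$ sets of size at most $m+1$ and cost at most $\kappa$. Hence there are at most $2(m+2)^2\kappa$ such bases. Since $1/2-1/1800<1/2.001$, this is a contradiction. ∎

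**Proposition 2.7.** *There is a constant $K$ such that $\mathcal P$ contains $m$-polytopes with at most $Km$ facets for infinitely many $m$.*

**Proof:** Put $\xi_j=1+x_j-\log j\ge1$ and $Y(m)=\xi_1+\dots+\xi_m=L(m)-\log m!+m$. Inequality (2.1) gives $Y(m)\le\frac{m+1}2\xi_m+O(m)$. By Lemma 2.6 we may apply (2.2) with $\alpha=3/2$, so $Y(m)\ge\frac23m\xi_m$ for infinitely many $m$. For these $m$ we get $\xi_m=O(1)$. ∎

## 3 The mean exponent

In this section we use Proposition 2.7 to show that the exponents of the weights cannot remain small on a hereditary class $\mathcal P$.

**Proposition 3.1.** *The mean exponent $E/\Phi$ is unbounded on $\mathcal P$.*

### 3.1 Exponential moments

We first show that a bound on the mean exponent would improve itself to a bound on exponential moments, for faces of every dimension.

**Lemma 3.2.** *Suppose that $E/\Phi\le C$ on $\mathcal P$. Then there are constants $q>1$, $y\in(0,1)$ and $B$ such that every $Q\in\mathcal P$ satisfies*

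$$U(Q):=\sum_{j\ge0}M_j^Q(q)\,y^j\le B\,\Phi(Q).$$

**Proof:** Put $V=\Phi-\frac12M_0(\frac12)$, so that $\Phi/2\le V\le\Phi$, and put $\kappa=2^{-C}/24$. Jensen's inequality gives $M_0(\frac12)\ge2^{-C}\Phi$. So if $Q\in\mathcal P$ has dimension $m$, then (1.3) and (1.4) give

$$\sum_Rc_RV(R)\le m\Bigl(V(Q)-\tfrac18M_0^Q(\tfrac12)\Bigr)\le m(1-3\kappa)V(Q).$$

Choose $q>1$ with $\theta:=q(1-3\kappa)/(1-\kappa)<1$, choose $y>0$ with $2qy^\kappa\le1$, and put $B=2/(1-\theta)$. We show by induction on $m$ that $U\le BV$. This is clear for $m=0$.

Write $U(Q)=U'+U''$, where $U'$ consists of the terms with $j\le\kappa m$. Lemma 1.3(d) gives $U''\le(2qy^\kappa)^m\Phi(Q)\le2V(Q)$. Since $D_rq^\delta\ge rq^{\delta-1}$ for $0\le\delta\le r$, Proposition 1.6 and the inductive hypothesis give

$$\frac{m(1-\kappa)}q\,U'\le\sum_Rc_RU(R)\le Bm(1-3\kappa)V(Q).$$

Hence $U(Q)\le(\theta B+2)V(Q)=BV(Q)$. ∎

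### 3.2 Proof of Proposition 3.1

Suppose that $E/\Phi$ is bounded, and take $q,y,B$ from Lemma 3.2. Let $Q\in\mathcal P$ be an $m$-polytope with $n\le Km$ facets, where $m$ is large, and put $s=\lfloor m/2\rfloor$. For a nonempty proper face $G$, let $\delta(G)=\mu_G'(1)/\varphi_G$.

We define a random chain $F_0\subset\dots\subset F_s$. The vertex $F_0$ equals $v$ with probability $\varphi_v/\Phi$, and we pass from $G$ to $F\gtrdot G$ with probability $\varphi_F/(\delta(G)\varphi_G)$. These probabilities sum to one by Lemma 1.3(a). Lemma 1.3(b) says that

$$\frac1{\delta(F_j)}\le\mathbb E\Bigl[\,1-\frac{n(F_{j+1})}{n(F_j)}\ \Big|\ F_j\Bigr].$$

Along any chain we have

$$\sum_{j<s}\Bigl(1-\frac{n(F_{j+1})}{n(F_j)}\Bigr)\le\log\frac{n(F_0)}{n(F_s)}\le\log2K.$$

Put $b=2\log2K$. By Markov's inequality, the event $\mathcal A$ that $\sum_{j<s}1/\delta(F_j)\le b$ has probability at least $1/2$.

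Let $1\le j<s$. On $\mathcal A$ we have $\prod_{i<j}\delta(F_i)^{-1}\le(b/j)^j$. A $j$-face $F$ has at most $n^j$ flags, so

$$\mathbb P(\mathcal A\text{ and }F_j=F)\le(bn/j)^j\,\varphi_F/\Phi.$$

By Jensen's inequality $\varphi_F\,q^{\delta(F)}\le\mu_F(q)$, so Lemma 3.2 gives

$$\mathbb E\bigl[1_{\mathcal A}\,q^{\delta(F_j)}\bigr]\le B\Bigl(\frac{bn}{jy}\Bigr)^j.$$

Apply Markov's inequality for each $j$. Since $\sum_{j\ge1}4^{-j}<1/2$, some chain in $\mathcal A$ satisfies $q^{\delta(F_j)}\le B\bigl(4bn/(jy)\bigr)^j$ for all $1\le j<s$. For this chain $\delta(F_j)\le C'j\log(m/j)$, with $C'$ independent of $m$ and $j$. Therefore

$$\sum_{1\le j<s}\frac1{j\log(m/j)}\le C'b.$$

The left side grows like $\log\log m$, which is a contradiction. ∎

## 4 Faces with few flags

We now prove the two main theorems.

### 4.1 Proof of Theorem 2.1

Suppose that the theorem fails for some $k$ and $\varepsilon$. Then there is a hereditary class $\mathcal P$ such that

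$$\operatorname{fl}(F)>(1+\varepsilon)2^jj!\qquad\text{for every }F\in\mathcal P\text{ of dimension }j\ge k.\tag{4.1}$$

We will show that $E/\Phi$ is bounded on $\mathcal P$, contradicting Proposition 3.1.

For a polytope of positive dimension and $0\le y\le1$, put $S(y)=\Phi-M_0(1-y)$. This function is increasing, and

$$y\Phi\le S(y)\le\min(\Phi,yE).\tag{4.2}$$

For a point we have $S=0$ and $E=0$. Define $\eta$ and $C$ by

$$e^{2\eta}=1+\varepsilon,\qquad C=6^k/(1-e^{-\eta}).$$

**Lemma 4.1.** *Fix $T\ge1$. There is a constant $C'$ such that, if $Q\in\mathcal P$ has sufficiently large dimension $m$ and $0<y\le y_1:=T/\sqrt m$, then*

$$S(y)\le C\bigl(S(y)-S(y/2)\bigr)+C'\Bigl(S(y^2/\eta)+2^{-\sqrt m}\,\Phi\,y/y_1\Bigr).\tag{4.3}$$

**Proof:** We may assume that $y_1\le\min(1/2,\eta)$. Put $p=1-y$ and $z=p^{-1}-p$, so that $z\le2ye^y$ and $z\le3y$. Let $w_j$ be the contribution of the $j$-faces to $W(p,y)$.

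For $0\le\theta\le1$, apply Lemma 1.4 with $t=(1-\theta)y$. Taking the constant term in $u$, and then the sum of the other terms at $u=\theta y$, gives

$$\sum_{j\ge0}w_j(1-\theta)^j\le M_0(1-\theta y),$$

$$\sum_{j\ge0}w_j\bigl(1-(1-\theta)^j\bigr)\le W(1-\theta y,\theta y)-M_0(1-\theta y)\le S(\theta y).$$

The last step uses $W(1-\theta y,\theta y)\le\Phi$, which is another case of Lemma 1.4. We take $\theta=0$ and $\theta=1/2$ in the first inequality, and $\theta=y/\eta$ in the second, to get

$$\sum_{j\ge1}w_j\le S(y),\qquad\sum_{j\ge1}2^{-j}w_j\le S(y)-S(y/2),\qquad\sum_{j>\eta/y}w_j\le2S(y^2/\eta).$$

Lemma 1.3(c) says that $S(y)\le\sum_{j\ge1}M_j(p)z^j$. We always have $M_j(p)z^j\le3^jw_j$, and for $j\ge k$ the hypothesis (4.1) gives $M_j(p)z^j\le e^{jy-2\eta}w_j$. We cover the sum by four ranges.

- The terms with $j<k$ contribute at most $6^k(S(y)-S(y/2))$.
- The terms with $k\le j\le\eta/y$ contribute at most $e^{-\eta}S(y)$.
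- The terms with $j\ge k$ and $\eta/y<j\le17my_1$ contribute at most $2e^{17T^2}S(y^2/\eta)$.
- For $j>17my_1$, Lemma 1.3(d) gives $M_j(p)z^j\le(3emy/j)^j\Phi\le\bigl(y/(2y_1)\bigr)^j\Phi$. These terms contribute at most $2^{-\sqrt m}\Phi\,y/y_1$.

Moving $e^{-\eta}S(y)$ to the left side gives (4.3). ∎

Choose $\lambda\in(0,1/2]$ with $C(1-2^{-\lambda})\le1/2$, and for each $R\in\mathcal P$ put

$$V(R)=\int_0^1S^R(y)\,y^{-1-\lambda}\,dy.$$

The integral converges by (4.2).

**Lemma 4.2.** *If $Q\in\mathcal P$ has sufficiently large dimension $m$, then $\sum_Rc_RV(R)\le(m-1)V(Q)$.*

**Proof:** Fix $T$, to be chosen at the end. The symbols $o(\cdot)$ refer to $m\to\infty$ with $T$ fixed, uniformly in $Q$. Let $I=\int_0^{y_1}S(y)y^{-1-\lambda}dy$. Changes of variable give

$$\int_0^{y_1}S(y/2)\,y^{-1-\lambda}dy\ge2^{-\lambda}I-\Phi y_1^{-\lambda},\qquad\int_0^{y_1}S(y^2/\eta)\,y^{-1-\lambda}dy\le(y_1/\eta)^\lambda I.$$

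Integrating (4.3) therefore gives $I\le(\tfrac12+o(1))I+(C+o(1))\Phi y_1^{-\lambda}$. Since $S\le\Phi$, we conclude that for large $m$,

$$V(Q)\le(3C+1/\lambda)\,\Phi\,y_1^{-\lambda}.\tag{4.4}$$

Because $S$ is increasing, $S(u)(2u)^{-\lambda}\log2\le V(Q)$ for $u\le1/2$. With (4.4) this shows that $S(y_1^2/\eta)=o(\Phi)$. Now put $y=y_1$ in (4.3). The left side is at least $\Phi-M_0(1-y_1/2)$, and the right side is at most $CM_0(1-y_1/2)+o(\Phi)$. So for large $m$,

$$M_0(1-y_1/2)\ge\frac\Phi{2(C+1)}.\tag{4.5}$$

By (1.3) and (1.4), we have

$$\sum_Rc_RS^R(y)\le m\Bigl(S(y)-\tfrac12y^2M_0(1-y)\Bigr)\qquad\text{for }0<y<1.$$

We integrate this against $y^{-1-\lambda}$, keep the negative term only for $y\le y_1/2$, and apply (4.5) and then (4.4). The result is

$$\sum_Rc_RV(R)\le m(1-\gamma y_1^2)\,V(Q)=(m-\gamma T^2)\,V(Q),$$

where $\gamma>0$ depends only on $C$ and $\lambda$, and not on $T$. It remains to choose $T\ge1$ with $\gamma T^2\ge1$. ∎

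Suppose that Lemma 4.2 holds for all $m>m_0$, where $m_0\ge1$. We claim that $E\le m_0V$ on $\mathcal P$. For a point both sides vanish. In dimensions $1,\dots,m_0$ we have $E\le m_0\Phi\le m_0V$ by (4.2). In dimension $m>m_0$, induction and (1.3) give

$$(m-1)E(Q)=\sum_Rc_RE(R)\le m_0\sum_Rc_RV(R)\le m_0(m-1)V(Q),$$

which proves the claim.

On the other hand, (4.2) gives

$$V\le\frac{\Phi^{1-\lambda}E^\lambda}{\lambda(1-\lambda)}.$$

Thus $(E/\Phi)^{1-\lambda}\le m_0/(\lambda(1-\lambda))$ on $\mathcal P$. This contradicts Proposition 3.1, and Theorem 2.1 is proved. ∎

### 4.2 Cubes and simplices

To deduce Theorem 2.2, we show that a face with few flags and many vertices is so close to being simple that Nikulin's argument applies to it.

**Lemma 4.3.** *A polytope of dimension $j-1$ which is not a simplex has at least $\frac43j!$ flags.*

**Proof:** We have $j\ge3$. If the polytope is simplicial, then it has at least $2(j-1)\ge\frac43j$ facets by the lower bound theorem [Ba], and the claim follows. Otherwise it has a facet $G$ which is not a simplex. A polytope has at least as many flags as the pyramid over any of its facets [BE], and the pyramid over $G$ has $j\operatorname{fl}(G)$ flags. So we are done by induction. ∎

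**Proof of Theorem 2.2:** Fix $k$. Theorem 2.1 provides a face $F$ of dimension $j\ge J$ with $\operatorname{fl}(F)\le(1+\varepsilon)2^jj!$, where we may take $\varepsilon$ as small and $j$ as large as we like. We write $o(1)$ for quantities that tend to zero as $\varepsilon\to0$ and $j\to\infty$.

Suppose that $F$ has $f_0\ge2^j$ vertices and has no $k$-simplex as a face. We must find a $k$-cube. We have $\operatorname{fl}(F)\le(1+\varepsilon)j!\,f_0$. Every vertex lies in at least $j!$ flags, and by Lemma 4.3 a vertex which is not simple lies in at least $\frac43j!$. So at most $3\varepsilon f_0$ vertices are not simple.

Put $N=f_0\binom jk$, and consider the pairs $(v,G)$ in which $G$ is a $k$-face of $F$ and $v$ is a vertex of $G$. Each pair lies in at least $k!(j-k)!$ flags, so there are at most $(1+\varepsilon)N$ pairs. The simple vertices account for at least $(1-3\varepsilon)N$ of them. Hence at most $4\varepsilon N$ of the $k$-faces contain a vertex which is not simple.

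Next we count triangles whose vertices are all simple. If $vu$ is an edge and $u$ is simple, then exactly one facet contains $u$ but not $v$. If $vuu'$ is a triangular face with simple vertices, this facet is the same for $u$ and $u'$, since some facet contains the edge $uu'$ but not $v$. Moreover, $k$ edges at a simple vertex $v$ cannot all end on one facet missing $v$, because the face that they span would be a $k$-simplex.

So there are at most $jkf_0$ such triangles. Each lies in $\binom{j-2}{k-2}$ faces of dimension $k$, and therefore at most $k^3N/(j-1)$ of the $k$-faces contain one.

Finally, choose a generic linear function. A simple vertex with $a$ ascending edges is the lowest or highest vertex of

$$\binom ak+\binom{j-a}k\ge2\binom{\lfloor j/2\rfloor}k$$

faces of dimension $k$. Thus $F$ has at least $(2^{-k}-o(1))N$ faces of dimension $k$. By the two preceding counts, the same lower bound holds for the number of $k$-faces with no triangular 2-face. There are at most $(1+\varepsilon)N$ pairs $(v,G)$, so one of these faces has at most $2^k+o(1)$ vertices, and hence at most $2^k$.

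By the theorem of Blind and Blind [BB], a $k$-polytope with no triangular 2-face has at least $2^k$ vertices, with equality only if it is a combinatorial cube. This completes the proof. ∎

**Remark 4.4.** The hypothesis (4.1) was used for all $j\ge k$ at once, in Lemma 4.1. This is why the argument does not determine the dimension of the small face. By Theorem 2.2, any hereditary class of counterexamples to the cube–simplex conjecture must contain $j$-polytopes with fewer than $2^j$ vertices for infinitely many $j$.
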